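# Poincaré–Einstein metrics are generically nondegenerate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anderson proved that the moduli space of Poincaré–Einstein metrics on $M$ is a Banach manifold when $\pi_1(\bar M,\partial M)=0$, and that the map to conformal infinity is Fredholm of index zero. We remove the topological hypothesis, in every dimension at least four and for conformal infinities of class $C^2$. We then prove that this map is a local diffeomorphism on an open dense set. In particular, a manifold carrying one Poincaré–Einstein metric fills an open set of conformal classes.

## 1. Introduction

### Setting

Let $\bar M$ be a compact connected manifold of dimension $n+1\ge4$, with interior $M$ and nonempty boundary. Fix a defining function $\rho$ and collar coordinates $(\rho,y)$. Tensors on $M$ are measured in a complete metric $\rho^{-2}\bar g$. Write $C^{k,\alpha}_\delta=\rho^\delta C^{k,\alpha}(M)$ and $C_\delta=\bigcap_kC^{k,\alpha}_\delta$.

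Fix a smooth metric $\gamma_*$ on $\partial M$. Each conformal class contains exactly one metric $\gamma=\gamma_*(e^A\cdot,\cdot)$ with $A$ symmetric and trace-free. This identifies the $C^2$ conformal classes with a Banach space $\mathcal C$. Tangent vectors at $\gamma$ are $\gamma$-trace-free symmetric tensors.

For a tensor $a$ on $\partial M$, let $Ea(\rho,\cdot)$ be its mollification at scale $\rho$, using charts, a partition of unity and an even nonnegative kernel. With a collar cutoff $\chi$ and a fixed interior metric $g_*$, put
$$g_\gamma=\chi\rho^{-2}(d\rho^2+E\gamma)+(1-\chi)g_*,\qquad \hat a=\chi\rho^{-2}Ea .$$

A *Poincaré–Einstein (PE) metric* is a metric $g\in g_\gamma+C_2$, for some $\gamma\in\mathcal C$, with $\operatorname{Ric}_g=-ng$. We topologize these metrics by $(\gamma,g-g_\gamma)\in\mathcal C\times C_2$. Let $\mathcal E$ be their quotient by diffeomorphisms of $M$ that extend continuously by the identity of $\partial M$, and let $\Pi[g]=\gamma$. Apart from the mollification and the use of norm topologies, this is the model of the moduli space used in [An1, §§4–5].

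Let
$$L=\nabla^*\nabla-2\mathring R,\qquad K=K_g=\ker_{L^2}L .$$
The metric is *nondegenerate* if $K=0$. Every $\kappa\in K$ has a leading term $\rho^{n-2}\nu(\kappa)$, where $\nu(\kappa)$ is a trace-free tensor on $\partial M$ (Lemma 2.1).

### Previous results

Graham–Lee [GL], Biquard [B1] and Lee [Lee] showed that $\Pi$ is a local diffeomorphism at nondegenerate metrics. Nondegeneracy is known under curvature conditions [B1, Lee, Fi]. It can fail, for example at the fold of the AdS–Schwarzschild family [An2] and at Delay's symmetry-breaking bifurcations [De].

Anderson [An1, Theorems 1.2, 5.5, 5.6] proved that the moduli space is a manifold and that $\Pi$ is Fredholm of index zero, assuming $\pi_1(\bar M,\partial M)=0$. His boundary data are $C^\infty$, or $C^{m,\alpha}$ with $m\ge3$ (and $m\le n-1$ when $n>3$). The key step is injectivity of $\nu$ on $K$, the weak nondegeneracy of Mazzeo–Pacard [MP]. It rests on unique continuation [AHe]; see also [B2].

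The survey [An2] states the manifold theorem without the topological hypothesis, and lists the case $n=3$, $m=2$ as open. The later, final version of [An1] requires the hypothesis, and its Remark 3.2 expects weak nondegeneracy to fail without it.

These results show that the image of $\Pi$ has finite codimension. They allow whole components of $\mathcal E$ to be degenerate. The Sard–Smale theorem does not exclude this, because regular values may have empty preimage. For a different boundary problem on compact domains, An–Huang [AH] proved generic nondegeneracy in dimension three, and under additional hypotheses in higher dimensions. They move the boundary inward, which is not possible at conformal infinity.

### New results

Let $\mathcal B$ be $C^\infty$, or any Banach space with continuous inclusions $C^\infty\subset\mathcal B\subset\mathcal C$. Examples are $C^m$ and $C^{m,\alpha}$ for all $m\ge2$. Give $\mathcal E^{\mathcal B}=\Pi^{-1}(\mathcal B)$ the topology induced from $\mathcal E\times\mathcal B$.

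**Theorem A.** *Let $\bar M$ be any manifold as above that carries a PE metric.*

1. *$\mathcal E^{\mathcal B}$ is a smooth Banach manifold (Fréchet if $\mathcal B=C^\infty$). The map $\Pi:\mathcal E^{\mathcal B}\to\mathcal B$ is smooth and Fredholm of index zero, with $\ker D\Pi_g\cong K_g$.*
2. *The nondegenerate metrics are open and dense in $\mathcal E^{\mathcal B}$. In suitable charts, the degenerate metrics are the zeros of a nonzero real-analytic function. Thus $\Pi$ is a local diffeomorphism on an open dense set, and the image of every nonempty open set has nonempty interior.*

**Theorem B.** *For every PE metric, $\nu$ is injective on $K$.*

The proof also shows that a PE metric of nonconstant curvature with a nonzero Killing field must have $\pi_1(\bar M,\partial M)=0$ (Proposition 4.1). Unlike the Witten–Yau theorem [WY], this needs no sign condition on the conformal infinity.

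The idea for Theorem A(2) is as follows. If an open set were degenerate, then along the fibres of $\Pi$ the linearized Dirichlet-to-Neumann relation would depend affinely on the Neumann datum. Solutions concentrating at a boundary point detect a quadratic dependence. We compute it and find that it is nonzero.

## 2. Preliminaries

Let $P(g)=\operatorname{Ric}_g+ng$, $\delta^*Z=\frac12\mathcal L_Zg$, $\beta=\delta+\frac12d\operatorname{tr}$, and $\square=\nabla^*\nabla+n$ on one-forms. At an Einstein metric,
$$2P'=L-2\delta^*\beta,\qquad P'\delta^*=0,\qquad 2\beta\delta^*=\square,\qquad \beta L=\square\beta .$$

We use Lee's Fredholm theorem [Lee] in the form [AILS, Theorem 1.6], which covers our metrics. It gives the following.

* $L$ is Fredholm of index zero with kernel $K$ on $C_\delta^{k,\alpha}$ for $0<\delta<n$, and on $\rho^\delta W^{k,p}$ for $1<p<\infty$, $0<\delta+n/p<n$.
* $\square$ is invertible on $C^{k,\alpha}_\delta$ for $-1<\delta<n+1$.

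If $\pi_K$ is the $L^2$ projection onto $K$, then $G=(L+\pi_K)^{-1}$ is therefore bounded for all the weights in the first item. In particular,
$$u\in C_\delta,\quad Lu\in C_{\delta'},\quad \delta,\delta'\in(0,n)\quad\Longrightarrow\quad u\in C_{\delta'}.\tag{2.1}$$
Elements of $K$ are trace-free and divergence-free, by the maximum principle applied to $\operatorname{tr}\kappa$ and $\beta\kappa$.

We also use interpolation: if $u$ lies in some $C_\delta$ and $|u|=O(\rho^{\sigma})$, then $u\in C_{\sigma'}$ for all $\sigma'<\sigma$.

### Boundary expansions

Put $D=\rho\partial_\rho$ and $N=-\rho\partial_\rho$. On the components $\rho^2u_{ab}$, the operator $L$ equals its indicial part $I$, plus terms containing $\rho\partial_y$ or an $O(\rho)$ coefficient. By [GL],
$$I=-D^2+nD+c,$$
where $c=0$ on tangential trace-free tensors, $c=n+1$ on mixed components, and $c=2n$ on the remaining components. The respective larger roots are $n$, $n+1$, and $\frac12(n+\sqrt{n^2+8n})>n+\frac43$. The smaller roots are nonpositive.

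Below, $Y$ denotes a smooth vector field on $\partial M$, extended to the collar and cut off. We have $\mathcal L_YC_\delta\subset C_{\delta-1}$. Since $\mathcal L_Yg\in C_0$, the commutator $[\mathcal L_Y,L]$ preserves each $C_\delta$.

**Lemma 2.1.** *Suppose $u\in C_\delta$ with $\delta>0$, and $Lu\in C_{n+\eta}$ with $0<\eta<1$. Then*
$$u=\rho^{n-2}\nu(u)+O(\rho^{n+\eta}),$$
*where $\nu(u)$ is a continuous trace-free tensor on $\partial M$. The expansion can be differentiated once along $N$.*

*Proof.* By (2.1), $u\in C_{n-\epsilon}$ for all $\epsilon>0$. Hence $\mathcal L_Yu\in C_{n-1-\epsilon}$ and $L\mathcal L_Yu\in C_{n-1+\eta}$. Applying (2.1) again gives $\mathcal L_Yu\in C_{n-1+\eta}$. Thus $Iu=O(\rho^{n+\eta})$. Now integrate this Euler equation at each $y$. ∎

If $a$ is trace-free, then $L\hat a$ and $\beta\hat a$ lie in $C_1$, and $\nabla_N\hat a=O(\rho)$. Green's formula on $\{\rho\ge\epsilon\}$ gives, for $\kappa\in K$,
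$$2\langle P'\hat a,\kappa\rangle=\langle L\hat a,\kappa\rangle=-n\int_{\partial M}\langle a,\nu(\kappa)\rangle_\gamma\,dV_\gamma.\tag{2.2}$$

**Lemma 2.2.** *If $\kappa\in K$ and $\nu(\kappa)=0$, then $\kappa-\delta^*Z\in C_{n+5/4}$ for some $Z\in C_n$.*

*Proof.* Lemma 2.1 and interior estimates give $\kappa\in C_{n+3/4}$. So Lemma 2.1 applies to $\mathcal L_Y\kappa$. Its leading coefficient is the distributional limit of $\mathcal L_Y(\rho^{2-n}\kappa)$, which is zero. Hence $\mathcal L_Y\kappa\in C_{n+3/4}$, and $I\kappa=O(\rho^{n+7/4})$.

Integrating, we find that modulo $O(\rho^{n+4/3})$ the tensor $\kappa$ has only mixed components, homogeneous of degree $n+1$. On tangential one-forms of that degree, the indicial part of $\delta^*$ produces only mixed components, with factor $-(n+2)/2$. Take $Z=-\frac2{n+2}\kappa(N,\cdot)$ near the boundary and interpolate. ∎

### Slices

Let $g_0$ be PE with conformal infinity $\gamma_0$. Following [B1, An1], set
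$$b=g_0+g_\gamma-g_{\gamma_0},\qquad g=b+u,\qquad \Phi(\gamma,u)=P(g)+\delta_g^*\beta_b(g).$$
The mollifier satisfies $\partial_\rho E\gamma=O(\rho)$ and $\partial^jE\gamma=O(\rho^{2-j})$ for $j\ge2$. The conformal change formula for Ricci curvature then shows that $\Phi:\mathcal C\times C_2^{k,\alpha}\to C_2^{k-2,\alpha}$ is real-analytic near $(\gamma_0,0)$. We take $k\ge3$.

Call a family of metrics *smooth* if it is smooth in $\mathcal C\times C_2^{k,\alpha}$ for every $k$. The next lemma is the standard slice theorem [B1, §I.4], [CDLS], adapted to our definitions.

**Lemma 2.3.** *The zeros of $\Phi$ near $(\gamma_0,0)$ are PE metrics with $\beta_bg=0$. They map homeomorphically onto a neighbourhood of $[g_0]$. Changes of slice preserve smooth families, and $\mathcal E$ is Hausdorff.*

*Proof.* Applying $\beta_g$ to $\Phi=0$ gives $(\nabla^*\nabla-\operatorname{Ric})\beta_bg=0$. So $\beta_bg=0$ by the maximum principle. Interior estimates give $u\in C_2$.

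Let $g$ be PE, let $b\in g+C_2$, and suppose both are close to $g_0$ in $C_0$. Put $\phi_X=\exp^{g_0}X$. The equation $\beta_b(\phi_X^*g)=0$ has the form
$$(\square+\text{small})X=-\beta_bg\in C_2.\tag{2.3}$$
Since $\square$ is invertible at weights $0$ and $2$, there is a unique small solution at weight $0$. It lies in $C_2$ and depends smoothly on smooth families.

Now let $\phi$ be an equivalence between two PE metrics. It is a quasi-isometry of a Gromov hyperbolic space that fixes the boundary. Every point is uniformly close to all three sides of some ideal triangle. By the Morse lemma, the displacement of $\phi$ is bounded in terms of its bi-Lipschitz constant.

Limits of $\phi$ based at points tending to infinity are isometries of $\mathbb H^{n+1}$ of bounded displacement, so they are the identity. Hence $\phi=\phi_X$ near infinity, with $X$ and its derivatives tending to zero. There $(\square+o(1))X\in C_2$, and cutting off gives $X\in C_2$. Thus $\phi^*$ preserves smooth families.

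If the two metrics coincide, then $\phi$ is the identity. Indeed, along a complete geodesic lying far out in the collar, the displacement is convex and tends to zero at both ends. Such geodesics cover an open set.

Finally, suppose $g_i\to g$, $g_i'\to g'$ and $\phi_i^*g_i'=g_i$. By the displacement bound, $\phi_i$ subconverges to an equivalence. This proves the Hausdorff property. If $g=g'$, all limits, including those based at points tending to infinity, are the identity. So $\phi_i\to\mathrm{id}$ in $C_0$, and uniqueness in (2.3) shows that a small slice injects into $\mathcal E$. Existence and smooth dependence in (2.3) give the remaining assertions. ∎

## 3. Unique continuation at infinity

The proof below couples a Carleman estimate to transport equations, as Biquard did in [B2], building on Mazzeo [Ma]. At our regularity, vanishing to infinite order is not known in advance and must also be proved.

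**Proposition 3.1.** *If $\kappa\in K$ and $\nu(\kappa)=0$, then $\kappa=\delta^*Z$ near $\partial M$, with $|Z|=O(\rho^n)$.*

*Proof.* **Coordinates.** For small $\epsilon$, the hypersurface $\{\rho=\epsilon\}$ is strictly convex and the curvature outside it is negative. Its outward normal exponential map gives $g=dr^2+g_r$, with $e^{-r}\asymp\rho$.

Let a prime denote $\nabla_{\partial_r}$, and let bars refer to the level sets. Write the shape operator as $S=1+B$. The Riccati equation is $B'+2B+B^2=O(e^{-2r})$, and
$$(\bar\nabla u)'=\bar\nabla u'-S\cdot\bar\nabla u+O(e^{-2r})u.\tag{3.1}$$
Differentiating the Riccati equation inductively shows that $B$ and all its covariant derivatives are $O(e^{-r})$. By the Gauss equation, so is the curvature of $g_r$.

Let $\|u\|_\lambda$ be the norm of $e^{\lambda r}u$ in $L^2(\{r\ge R\},e^{-nr}dV_g)$. Throughout, $\lambda\ge\lambda_0=n+\frac98>4$.

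Suppose $U'+(\Lambda+O(e^{-r}))U=F$, where $\Lambda$ is constant and diagonal with entries at most $4$, and $U=o(e^{-4r})$. Gronwall's and Young's inequalities give
$$|U(r)|\le C\int_r^\infty e^{4(s-r)}|F(s)|\,ds,\qquad \|U\|_\lambda\le C\lambda^{-1}\|F\|_\lambda.\tag{3.2}$$
By (3.1), each tangential derivative raises the corresponding entry of $\Lambda$ by one.

**Gauge.** Let $\tilde\kappa\in C_{n+5/4}$ be the tensor from Lemma 2.2. Solve from infinity
$$f'=\tilde\kappa(\partial_r,\partial_r),\qquad X'-SX=2\tilde\kappa(\partial_r,\cdot)^{\rm tan}-\bar\nabla f .$$
Since $n+\frac54>4$, (3.2) controls four tangential derivatives of $f$ and three of $X$. Thus $h=\tilde\kappa-\delta^*(f\,dr+X)$ is tangential and solves $P'h=0$. Moreover $\nabla_r^i\bar\nabla^jh=O(e^{-(n+5/4)r})$ for $i,j\le2$. It suffices to show that $h=0$ for large $r$.

**Equations.** With $H=\operatorname{tr}S$, the Einstein equations are
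$$H'+|S|^2=n,\qquad \overline{\operatorname{div}}\,S=\bar dH,\qquad S'+HS=\overline{\operatorname{Ric}}+n .$$
The variation of $S$ is $\frac12h'+\frac12[S,h]$. Put $\theta=\operatorname{tr}h$, $\omega=\overline{\operatorname{div}}\,h-\bar d\theta$, and $\mathcal Pu=u''+nu'+\bar\Delta u$, where $\bar\Delta=-\bar\nabla^*\bar\nabla$. Linearizing gives
$$\begin{aligned}
(\theta'+2\theta+2\langle B,h\rangle)'&=2\langle B',h\rangle,\\
\omega'+\omega&=O(e^{-r})(h,\bar\nabla h),\\
\mathcal Ph&=2\bar\delta^*\omega+\bar\nabla^2\theta-\theta'g_r+O(e^{-r})(h,h').
\end{aligned}$$
The error terms are linear, with coefficients all of whose derivatives are $O(e^{-r})$. Define
$$\mathcal N_\lambda(u)=\lambda^2\|u\|_\lambda+\lambda\|u'\|_\lambda+\lambda\|\bar\nabla u\|_\lambda+\|\bar\nabla^2u\|_\lambda .$$
Apply (3.2) twice to the first equation, with up to two tangential derivatives. Apply it once to the second, with up to one. The third equation then gives
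$$\|\mathcal Ph\|_{\lambda+1}\le C\lambda^{-1}\mathcal N_\lambda(h).\tag{3.3}$$

**Carleman estimate.** We claim that, for a large $R$ independent of $\lambda\ge\lambda_0$,
$$\mathcal N_\lambda(u)\le C\lambda^{1/2}\|\mathcal Pu\|_\lambda\tag{3.4}$$
whenever $u$ vanishes near $r=R$ and both sides are finite.

By approximation, assume $u$ has compact support. Put $v=e^{\lambda r}u$, $c=\lambda(\lambda-n)\asymp\lambda^2$ and $\mathcal Sv=v''+\bar\Delta v+cv$. Then $e^{\lambda r}\mathcal Pu=\mathcal Sv-(2\lambda-n)v'$. Integration by parts against $e^{-nr}dV_g$, together with (3.1), gives
$$\begin{aligned}
-2\langle\mathcal Sv,v'\rangle&=2\|\bar\nabla v\|^2+O(e^{-R})\big(\|v'\|^2+\|\bar\nabla v\|^2+c\|v\|^2\big),\\
c\|v\|^2&\le C\big(c^{-1}\|\mathcal Sv\|^2+\|v'\|^2+\|\bar\nabla v\|^2\big).
\end{aligned}$$
Expanding the square and taking $R$ large, we obtain
$$\|\mathcal Sv\|^2+\lambda^2\|v'\|^2+\lambda\|\bar\nabla v\|^2+\lambda^3\|v\|^2\le C\|\mathcal Pu\|_\lambda^2 .$$
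The elliptic estimate for $v''+\bar\Delta v=\mathcal Sv-cv$ bounds $\bar\nabla^2v$. This proves (3.4).

**Conclusion.** Let $u$ be $h$ times a cutoff that vanishes near $r=R$ and equals $1$ for $r\ge R+1$. We know $\mathcal N_{\lambda_0}(h)<\infty$.

Suppose $\mathcal N_\lambda(h)<\infty$, and apply (3.4) to $m_Tu$, where $m_T=(e^{-r}+e^{-T})^{-\epsilon}$. The commutator term is at most $C\epsilon\lambda^{-1}\mathcal N_\lambda(m_Tu)$. It is absorbed for a small $\epsilon>0$ independent of $\lambda$. Letting $T\to\infty$ and using (3.3) gives $\mathcal N_{\lambda+\epsilon}(h)<\infty$. So $\mathcal N_\lambda(h)$ is finite for every $\lambda$.

Now (3.3) and (3.4) give
$$\mathcal N_\lambda(h)\le C\lambda^{-1/2}\mathcal N_\lambda(h)+C\lambda^2e^{\lambda(R+1)} .$$
Letting $\lambda\to\infty$ shows that $h=0$ for $r>R+1$. ∎

## 4. Removing the topological hypothesis

Suppose first that $g$ has constant curvature. On transverse traceless tensors, $L=\nabla^*\nabla-2$, and the Weitzenböck formula gives $\nabla^*\nabla\ge n+1$. So $K=0$. For the rest of this section, assume that the Weyl tensor $W$ is not identically zero.

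Let $p:\tilde M\to M$ be the universal cover, $\Gamma$ its deck group, and $\mathcal G$ its isometry group, with identity component $\mathcal G_0$. As in [FW], consider the normal subgroup $\Gamma_0=\Gamma\cap\mathcal G_0$ of $\Gamma$. Let $\mathfrak k$ be the Lie algebra of $\Gamma_0$-invariant Killing fields on $\tilde M$.

Since $|W|\to0$ at infinity, the $\mathcal G$-orbit of a point where $W\ne0$ projects into a compact subset of $M$. The action is proper, so $\Gamma\backslash\mathcal G$ is compact. Its open and closed subset $\Gamma_0\backslash\mathcal G_0$ is compact too.

It follows that $p(\mathcal G\,p^{-1}(C))$ is relatively compact for every compact $C\subset M$. So if $U$ is a collar of $\partial M$, orbits of points sufficiently far out stay in $p^{-1}(U)$. Since $\mathcal G_0$ is connected, **$\Gamma_0$ preserves each component of $p^{-1}(U)$**.

**Proposition 4.1.** *If $\mathfrak k\ne0$, then $p^{-1}(U)$ is connected. Equivalently, $\pi_1(\bar M,\partial M)=0$.*

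The proof is a Frankel-type second variation argument in an optical metric. It is modelled on Lorentzian topological censorship [GSWW].

*Proof.* **An invariant convex domain.** Because $\mathcal G$ has a cocompact lattice, $\Gamma\backslash\mathcal G$ carries a right-invariant probability measure. Set
$$f(x)=\int_{\Gamma\backslash\mathcal G}\rho^{-1}(p(ax))\,da .$$
This function is $\mathcal G$-invariant and descends to a proper function on $M$. It is strictly convex far out, since $\nabla^2\rho^{-1}=\rho^{-1}(g+o(1))$.

For a large regular value $c_0$, let $\Omega$ be the component of $\{f\le c_0\}$ containing the connected set $p^{-1}(M\setminus U)$. It is invariant under $\Gamma$ and $\mathcal G_0$, and $\Gamma\backslash\Omega$ is compact. Its boundary is strictly convex, lies in $p^{-1}(U)$, and meets every component of $p^{-1}(U)$. Suppose for contradiction that $\partial\Omega$ is disconnected.

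**Commuting Killing fields.** The identity component of $\operatorname{Isom}(\Gamma_0\backslash\tilde M)$ has Lie algebra $\mathfrak k$. Its orbits lie in the compact images of $\mathcal G_0$-orbits, so it is a compact group. The group $\Gamma$ acts on it by automorphisms.

If this group is a torus, let $k$ be its dimension and put $\mathcal W=\{\pm X_1\wedge\dots\wedge X_k\}$ for an integral basis. Otherwise put $k=1$, and let $\mathcal W$ be the unit sphere of $[\mathfrak k,\mathfrak k]$ for minus the Killing form.

In both cases $\mathcal W$ is compact and $\Gamma$-invariant. The functions $v=|X_1\wedge\dots\wedge X_k|$ associated with its elements are therefore uniformly bounded on $\Omega$. Their zero sets are locally finite unions of zero sets of Killing fields, and so have codimension at least two.

**A minimizing path.** Put
$$u=\tfrac1{2k}\log(v^2+\epsilon^2),\qquad \vartheta=\frac{\epsilon^2}{v^2+\epsilon^2},\qquad \hat g=e^{-2u}g .$$
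Let $\ell(\epsilon)$ be the least $\hat g$-length of a path in $\Omega$ joining distinct boundary components, minimized also over $\mathcal W$. By cocompactness it is attained, by a geodesic $c$ orthogonal to $\partial\Omega$ at both ends.

As $\epsilon\downarrow0$, $\ell(\epsilon)$ increases. It stays bounded, because some competing path avoids $\{v=0\}$. Using $c$ as a competitor for $2\epsilon$ gives
$$\int_c\vartheta\,d\hat s\le C\big(\ell(\epsilon)-\ell(2\epsilon)\big)\longrightarrow0.\tag{4.1}$$

The fields $X_i$ are Killing for $\hat g$ and tangent to $\partial\Omega$. Hence $c$ is everywhere orthogonal to them.

If a linear combination $X$ of the $X_i$ vanishes at a point of $c$, then it vanishes along $c$. This is Kleiner's isotropy argument. At an interior point, moving one half of $c$ by the flow of $X$ produces another minimizer, which cannot have a corner. At an endpoint, the flow fixes the normal. In both cases the flow fixes the tangent vector of $c$, and hence all of $c$.

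By (4.1), $c$ is not contained in $\{v=0\}$ for small $\epsilon$. So $v>0$ along $c$.

**Second variation.** Near $c$, form the local Riemannian quotient $Q$ by the $X_i$. It has dimension $d=n+1-k$. Put $w=\frac1k\log v$.

At a given point, take a basis of the commuting fields that is orthonormal there. Bochner's formula for their Gram matrix gives
$$\Delta_{\tilde M}\log v=kn+\sum_i|\nabla X_i|^2-2\sum_{i,j}|\nabla_{X_i}X_j|^2\ge kn .$$
The inequality holds because $\nabla X_j$ is skew and $\nabla_{X_i}X_j$ is horizontal. Now $u$ is a convex function of $w$ with derivative $1-\vartheta$. Therefore
$$\Delta_Qu+k\langle dw,du\rangle=\Delta_{\tilde M}u\ge n(1-\vartheta).$$
O'Neill's formula [Be, 9.36c] and the Cauchy–Schwarz inequality give
$$\operatorname{Ric}_Q\ge-ng+k\nabla^2w+k\,dw^2 .$$
The conformal change formulas on $Q$ are
$$\begin{aligned}
\widehat{\operatorname{Ric}}&=\operatorname{Ric}_Q+(d-2)(\hat\nabla^2u-du^2)+(\Delta_Qu)g,\\
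\hat\nabla^2w&=\nabla^2w+2\,du\,dw-\langle du,dw\rangle g .
\end{aligned}$$
Let dots denote derivatives in $\hat g$-arclength. Combining these formulas yields
$$e^{-2u}\widehat{\operatorname{Ric}}(\dot c,\dot c)\ge\frac d{d\hat s}\Big[e^{-2u}\big((d-2)\dot u+k\dot w\big)\Big]+e^{-2u}\big((d-2)\dot u^2+k\dot w^2\big)-n\vartheta .$$

Let $\mathbf n$ be the outward $g$-unit normal of $\Omega$, and $H$ its mean curvature in $\tilde M$. The mean curvature of the boundary in $(Q,\hat g)$ is $\hat H=e^u(H-k\partial_{\mathbf n}w-(d-1)\partial_{\mathbf n}u)$.

Paths in $Q$ lift horizontally, so $c$ minimizes there too. Sum its second variations over $e^{-u}$ times a parallel orthonormal normal frame:
$$\begin{aligned}
0&\le\int_ce^{-2u}\big((d-1)\dot u^2-\widehat{\operatorname{Ric}}(\dot c,\dot c)\big)\,d\hat s-\sum_{\rm ends}e^{-2u}\hat H\\
&\le\int_ce^{-2u}(\dot u^2-k\dot w^2)\,d\hat s+n\int_c\vartheta\,d\hat s-\sum_{\rm ends}e^{-u}(H-\partial_{\mathbf n}u).
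\end{aligned}$$
When $d=1$ the first line reads $0\le0$, and the computation remains valid.

In the last line, the first integral is nonpositive because $|\dot u|\le|\dot w|$. The second tends to zero by (4.1). Finally, $\partial_{\mathbf n}w$ is the average of the second fundamental form over the orbit directions. So $\partial_{\mathbf n}u$ is at most the largest principal curvature. By strict convexity and boundedness of $v$, the quantity $e^{-u}(H-\partial_{\mathbf n}u)$ has a positive lower bound independent of $\epsilon$. This is a contradiction. ∎

**Proof of Theorem B.** Suppose $\kappa\in K$ and $\nu(\kappa)=0$. By Proposition 3.1, $\kappa=\delta^*Z$ on a collar $U$, with $Z\to0$ at infinity.

Write $\nabla Z=\kappa+\omega$ with $\omega$ skew. As for Killing fields, $\nabla\omega$ is a linear expression in $Z$ and $\nabla\kappa$. Thus $(Z,\omega,1)$ is parallel for a connection on $T^*M\oplus\Lambda^2\oplus\mathbb R$. This connection is real-analytic, because $g$ and $\kappa$ are analytic in harmonic coordinates.

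On a simply connected manifold, local parallel sections of an analytic connection extend globally [KN, II.10]. So for each component $U_j$ of $p^{-1}(U)$, the lift of $Z$ to $U_j$ extends to a field $Z_j$ on $\tilde M$ with $\delta^*Z_j=p^*\kappa$.

The group $\Gamma$ permutes the $Z_j$, and $\Gamma_0$ fixes each of them. Hence $Z_i-Z_j\in\mathfrak k$. By Proposition 4.1, either $\mathfrak k=0$ or there is only one component. In both cases all the $Z_j$ coincide, so they descend to an extension of $Z$ to $M$. Then $\square Z=2\beta\kappa=0$, and the maximum principle gives $Z=0$. ∎

## 5. Proof of Theorem A(1)

At $(\gamma_0,0)$ we have $D\Phi(a,u)=P'\hat a+\frac12Lu$. Let $T\subset\mathcal C$ be the annihilator of $\nu(K)$ under the pairing (2.2). By Theorem B, its codimension is $\dim K$. Since $C^\infty$ is dense in $\mathcal C$, we can choose a complement $F\subset C^\infty$.

By (2.2), $D\Phi$ restricts to an isomorphism on $F\times K^\perp$. The analytic implicit function theorem parametrizes the slice by points $z=(x,\kappa)$ of a ball in $T\times K$, with
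$$\Pi(g_z)=x+f(x,\kappa),\qquad f\text{ analytic with values in }F.\tag{5.1}$$
At the centre, $Df=0$. By elliptic regularity, the implicit function theorem applies at every point of this ball for every $k$. So $g_z$ is a smooth family, and Lemma 2.3 shows that these charts are smoothly compatible.

Since $F\subset C^\infty$, we have $\Pi(g_z)\in\mathcal B$ exactly when $x\in\mathcal B$. The charts therefore restrict to charts of $\mathcal E^{\mathcal B}$, modelled on $(T\cap\mathcal B)\times K$. Formula (5.1) gives the remaining assertions. ∎

We record three consequences:

* Metrics with smooth conformal infinity are dense in $\mathcal E$.
* At every $g$, the image of $D\Pi$ is the annihilator of $\nu(K_g)$.
* The metric $g_z$ is degenerate exactly when $\det\partial_\kappa f(z)=0$.

## 6. Proof of Theorem A(2)

It suffices to show that no nonempty open subset of $\mathcal E$ consists of degenerate metrics. Indeed, suppose $\det\partial_\kappa f$ vanishes on an open subset of a $\mathcal B$-chart. By analyticity along segments, it vanishes on that whole chart. By density, it then vanishes on the corresponding chart of $\mathcal E$.

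Suppose such an open set exists. Nullity is upper semicontinuous, so it is a positive constant on a smaller open set. Choose $[g]$ there with smooth conformal infinity $\gamma$.

### Step 1. A conormal representative

Let $\mathcal A_\delta$ consist of the tensors that remain in $C_\delta$ under any number of the derivatives $\mathcal L_Y$. We may assume $g-g_\gamma\in\mathcal A_2$, by the following standard argument (compare [CDLS]).

Cut off $g-g_\gamma$ far out. This gives a metric $b$ that equals $g_\gamma$ near infinity and is close to $g$ in $C_0$. By (2.3), we may arrange $\beta_bg=0$. Now apply $j$ derivatives $\mathcal L_Y$ to the gauged Einstein equation for $u=g-b$. If the lower derivatives of $u$ lie in $C_2$, then the $j$th derivative $u_j$ lies in $C_1$ and $Lu_j\in C_2$. By (2.1), $u_j\in C_2$.

We use the chart centred at this $g$. Constant nullity means $\partial_\kappa f\equiv0$. So the conformal infinity and the image of $D\Pi$ depend only on $x$.

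### Step 2. Affine motion of the Neumann datum

Let $v=\partial_\kappa g_z\cdot\dot\kappa$, with $\dot\kappa\in K$. Then $P'_{g_z}v=0$. Also $\beta_bv=0$, because $b$ depends only on $x$. Thus
$$L_{g_z}v=2\delta^*(\beta_{g_z}-\beta_b)v,$$
and the operator on the right has coefficients in $C_2$. Iterating (2.1) gives $v\in C_{n-1}$. Hence $\beta_{g_z}v$ and $L_{g_z}v$ lie in $C_{n+1}$. Lemma 2.1 now gives
$$v=\rho^{n-2}\nu_z(\dot\kappa)+O(\rho^{n+3/4}).\tag{6.1}$$
This is locally uniform in $z$, since $L_{g_z}+\pi_K$ is a small perturbation of an invertible operator.

On finite-dimensional families, $\nu_z$ is smooth in $z$, and (6.1) can be differentiated in $z$ with error $O(\rho^{n+2/3})$. To see this, let $V(z,\rho,y)$ denote the components of $\rho^{2-n}v$. The difference $V(z,\rho,y)-V(z,\rho/2,y)$ is $O(\rho^{3/4})$, and each of its $z$-derivatives is $O(\rho^{-n})$. Interpolation in $z$ shows that each derivative is $O(\rho^{2/3})$. Now sum dyadically.

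At $g_z$, the tensor $v-2\delta^*\square^{-1}\beta v$ lies in $K_{g_z}$ and has the same leading term as $v$. So $\nu_z$ takes values in the annihilator of $\operatorname{im}D\Pi$. That space depends only on $x$ and has dimension at most $\dim K$. By Theorem B, $\nu_z$ is injective at the centre. It is therefore an isomorphism onto that space nearby.

Fix $0\ne\kappa_*\in K$ and put $\tau=\nu(\kappa_*)\ne0$. Take any line through the centre of the chart, with parameter $\epsilon$. Flow it, at fixed $x$, by
$$\partial_s\kappa=\nu_{(x,\kappa)}^{-1}\,\nu_{(x,0)}\,\kappa_* .$$
We obtain Einstein metrics $g_{s,\epsilon}$ for which the leading coefficient of $\partial_sg_{s,\epsilon}$ **does not depend on $s$**.

From now on we work modulo $s^3$. Write
$$g_s=g_{s,0}=g+s\kappa_*+s^2w,\qquad h_s=\partial_\epsilon g_{s,\epsilon}|_{\epsilon=0}=h+sh_1+s^2h_2 .$$
The curve $g_s$ does not depend on the chosen line, and $P'_{g_s}h_s=0$. Let $a$ be the variation of the conformal infinity along the line. Differentiating (6.1) and interpolating gives
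$$w\in C_{n+1/2},\qquad h\in\hat a+C_1,\qquad h_1\in C_{n-1/4},\qquad h_2\in C_{n+1/2}.\tag{6.2}$$

### Step 3. Normalizing $w$

Commuting with $\mathcal L_Y$ and using (2.1) gives $\kappa_*\in\mathcal A_\delta$ for all $\delta<n$. The indicial equation then gives $\kappa_*\in\rho^{n-2}\tau+\mathcal A_{n+1/2}$, with $\tau$ smooth.

The $s^2$ term of $\Phi=0$ gives $Lw\in\mathcal A_{2n}$. The same argument and (6.2) show that $w\in\mathcal A_{n+1/2}$. The $s^2$ term of $P(g_s)=0$ shows that $P'w$ is a term homogeneous of degree $2n$, modulo $\mathcal A_{2n+1/2}$.

Suppose $w\in\mathcal A_\delta$, with $n<\delta<2n$ and $\delta\in\frac12+\mathbb Z$. Modulo $\mathcal A_{\delta+1}$, the operators $\delta^*$ and $P'$ act by their indicial parts. Integrating the indicial gauge equations from $\rho=0$ gives $X\in\mathcal A_\delta$ such that $w+\mathcal L_Xg$ is tangential modulo $\mathcal A_{\delta+1}$.

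On tangential tensors, the indicial part of $2P'$ acts on the trace-free part by $-D(D-n)$. Its normal-normal component is $-D(D-2)$ applied to the trace. Integrating these equations improves the weight by one, until the forcing term of degree $2n$ appears. After finitely many steps we have
$$w\in\rho^{2n-2}q+\mathcal A_{2n+1/2},\tag{6.3}$$
where $q$ is tangential and is determined pointwise by $\gamma$ and $\tau$.

These changes amount to pulling back by the time-$s^2$ flow of a field $X\in C_{n+1/2}$. This adds $\mathcal L_Xh$ to $h_2$, so (6.2) is preserved.

### Step 4. A quadratic identity

For each natural operator of $g_s$, the coefficient of $s^j$ is now an operator with coefficients in $C_{jn}$, for $j=1,2$. Replace $h_s$ by $h_s-2\delta_s^*\square_s^{-1}\beta_sh_s$, computed order by order in $s$. Then $L_{g_s}h_s=0$. The bounds (6.2) persist, because $\square$ is invertible at all the weights involved.

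Write $g_s=g(J_s\cdot,\cdot)$. The map
$$U_su=(\det J_s)^{-1/4}\,u(J_s^{1/2}\cdot,J_s^{1/2}\cdot)$$
is unitary from $L^2(g)$ to $L^2(g_s)$. Expand
$$U_s^{-1}L_{g_s}U_s=L+sA_1+s^2A_2 .$$
Each $A_j$ is formally self-adjoint, of order at most two, with coefficients in $C_{jn}$. Replace $h_s$ by $U_s^{-1}h_s$, which again preserves (6.2). Then
$$Lh=0,\qquad Lh_1+A_1h=0,\qquad Lh_2+A_1h_1+A_2h=0 .$$

The second equation gives $A_1h\perp K$ and $h_1\in-GA_1h+K$. Pair the third equation with $h$. Since $h$ is bounded and $h_2\in C_{n+1/2}$, we have $\langle Lh_2,h\rangle=0$. Hence
$$\langle A_2h,h\rangle=\langle GA_1h,A_1h\rangle.\tag{6.4}$$

This identity holds for **every** solution $h\in\hat a+C_1$ of $Lh=0$ with $a$ trace-free. Indeed, (2.2) shows that such an $a$ lies in the image of $D\Pi$. Two solutions with the same $a$ differ by an element of $K$, and tangent vectors in $K$ are unchanged by the gauge correction. The identity extends to complex $h$ with Hermitian products.

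### Step 5. Concentration at a boundary point

Choose $y_0$ with $\tau(y_0)\ne0$. Take coordinates centred there in which $\gamma(y_0)$ is Euclidean and $\tau(y_0)=\operatorname{diag}(\tau_1,\dots,\tau_n)$. By (6.3), dilating $g_s$ about $y_0$ and rescaling $s$ gives the family
$$g_s^0=t^{-2}\big(dt^2+|dy|^2+st^n\tau(y_0)+s^2t^{2n}q(y_0)\big)$$
on the upper half-space. It is Einstein modulo $s^3$. Let $L_0,A_1^0,A_2^0$ be its operators as in Step 4. Since hyperbolic space is nondegenerate, $L_0:W^{2,2}\to L^2$ is invertible.

Let $\psi$ be the Macdonald function of order $n/2$. With $D=t\partial_t$, it satisfies
$$D^2\psi=(n^2/4+t^2)\psi .\tag{6.5}$$
The function $\varphi(t)=t^{n/2}\psi(t)$ decays exponentially, and $\varphi(t)=\varphi(0)+O(t^2)$ at zero.

Let $e(\xi)$ be a smooth family of symmetric matrices, compactly supported in $\mathbb R^n\setminus\{0\}$, with $\operatorname{tr}e(\xi)=0$ and $e(\xi)\xi=0$. Set
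$$h^0=t^{-2}\int e^{i\xi\cdot y}\varphi(t|\xi|)\,e(\xi)\,d\xi .$$
Then $L_0h^0=0$. This follows from (6.5), the case $s=0$ of (6.9) below, and invariance under rotations and dilations. We claim that
$$\langle A_2^0h^0,h^0\rangle=\langle L_0^{-1}A_1^0h^0,A_1^0h^0\rangle.\tag{6.6}$$

Choose a $\gamma$-orthonormal coframe $\theta^i$ equal to $dy^i$ at $y_0$. Put $\theta^0=d\rho$ and $\mathbf x=(\rho,y)$. With a fixed cutoff $\chi_0$ near $y_0$, transplant tensors from the half-space by
$$T_\lambda(t^{-2}u_{ab}\,dx^adx^b)=\chi_0\,\rho^{-2}u_{ab}(\lambda\mathbf x)\,\theta^a\theta^b .$$
Put $u_\lambda=T_\lambda h^0$. Its boundary value is trace-free.

In this frame, $L$ and $L_0$ have the same indicial part. Each term of their difference either has an $O(\rho)$ coefficient, or has an $O(|\mathbf x|)$ coefficient and contains $\rho\partial_y$. Consequently, for all $j$ and $m$,
$$|\nabla^jLu_\lambda|\le C_{j,m}\,\rho\,(1+\lambda|\mathbf x|)^{-m}.\tag{6.7}$$
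In particular $\pi_KLu_\lambda=O(\lambda^{-n-1})$. By (2.2), there is $a_\lambda\in F$ of size $O(\lambda^{-n-1})$ with $L(u_\lambda-\hat a_\lambda)\perp K$. So (6.4) applies to
$$h_\lambda=u_\lambda-\hat a_\lambda-GL(u_\lambda-\hat a_\lambda).$$

Choose $p>1$ and $\mu$ with $n-1<\mu<n/p$. Then $p<2$, and (6.7) gives
$$\|\rho^\mu L(u_\lambda-\hat a_\lambda)\|_{W^{k,p}}=O(\lambda^{-1-\mu})=o(\lambda^{-n}).$$
The operator $G$ is bounded on $\rho^{-\mu}W^{k,p}$. By bounded geometry, $W^{k,p}\subset W^{2,2}$ for large $k$. Therefore
$$\|\rho^n(h_\lambda-u_\lambda)\|_{W^{2,2}}=o(\lambda^{-n}),\qquad \|\rho^nu_\lambda\|_{W^{2,2}}=O(\lambda^{-n}).$$
Both sides of (6.4) are bounded quadratic forms in $\|\rho^nh\|_{W^{2,2}}$. So $u_\lambda$ satisfies (6.4) up to an error $o(\lambda^{-2n})$.

Rescaling and dominated convergence give
$$\lambda^{2n}\langle A_2u_\lambda,u_\lambda\rangle\to\langle A_2^0h^0,h^0\rangle,\qquad \|\lambda^nA_1u_\lambda-T_\lambda A_1^0h^0\|_{L^2}\to0 .$$
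Finally let $v=L_0^{-1}A_1^0h^0\in W^{2,2}$. Since $T_\lambda v\to0$ weakly, we have $(L+\pi_K)T_\lambda v-T_\lambda L_0v\to0$ in $L^2$. Hence $GT_\lambda A_1^0h^0-T_\lambda v\to0$ in $L^2$. This proves (6.6).

### Step 6. The model identity fails

Put $r=-\log t$. For a metric $dr^2+\sum a_i(r)^2(dy^i)^2$, write $k_i=a_i'/a_i$ and $H=\sum k_i$. The Einstein equations are $k_i'+Hk_i=n$ and $H'+\sum k_i^2=n$. Modulo $s^3$, they are solved by
$$\log a_i^2=2r+s\tau_it^n-cs^2t^{2n},\qquad c=\frac{|\tau|^2}{8(n-1)},\tag{6.8}$$
where now $|\tau|^2=\sum\tau_i^2$. Since the Einstein equation determines $q$ from $\tau$, this family is $g_s^0$.

Apply Plancherel's theorem in $y$ to (6.6). The resulting integrand is continuous in $\xi\neq0$. Indeed, a rotation and a dilation reduce it to a fixed frequency, where it is polynomial in $\tau$, $q$ and the polarization. Concentrating $e(\xi)$ shows that the identity holds at the single frequency $\xi=(1,0,\dots,0)$, with polarization $dy^2dy^3$. This is possible because $n\ge3$.

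The $23$ component is the only one that is odd under each of the reflections $y^2\mapsto-y^2$ and $y^3\mapsto-y^3$. So all our operators preserve it.

Let $h=\phi\,a_2a_3(dy^2\otimes dy^3+dy^3\otimes dy^2)$, with $\phi=\phi(r,y^1)$. Then
$$\tfrac12|\nabla h|^2=|d\phi|^2+(k_2^2+k_3^2)|\phi|^2,\qquad \mathring Rh=k_2k_3h .$$
Thus $L$ acts on $\phi$ as $-\Delta+(k_2-k_3)^2$. Conjugating by $U_s$ and by $e^{nr/2}$ gives the operator
$$-\partial_r^2+\tfrac12H'+\tfrac14H^2+a_1^{-2}+(k_2-k_3)^2=\mathcal H+sV_1+s^2V_2\tag{6.9}$$
on $L^2(dt/t)$. By (6.8),
$$\mathcal H=-D^2+\tfrac{n^2}4+t^2,\qquad V_1=-\tau_1t^{n+2},$$
$$V_2=\big(\tfrac12\tau_1^2+c\big)t^{2n+2}+\Big(\tfrac{n^2}4(\tau_2-\tau_3)^2-\tfrac{n^3}2c\Big)t^{2n}.$$
The identity (6.6) therefore says that
$$\mathcal Q:=\langle V_2\psi,\psi\rangle-\langle\mathcal H^{-1}V_1\psi,V_1\psi\rangle=0 .$$

Let $I_j=\int_0^\infty t^j\psi^2\,dt/t$, which is finite and positive for $j>n$. Equation (6.5) gives $D^3(\psi^2)=(n^2+4t^2)D(\psi^2)+4t^2\psi^2$. Integrating against $t^j$ yields $4(j+1)I_{j+2}=j(j^2-n^2)I_j$. In particular,
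$$I_{2n+2}=\frac{3n^3}{2(2n+1)}I_{2n}.$$
Equation (6.5) also gives
$$\mathcal H\Big(t^n\big(\tfrac n2\psi-D\psi\big)\Big)=2(n+1)t^{n+2}\psi ,$$
and the function in parentheses lies in $L^2(dt/t)$. One integration by parts then shows that
$$\langle\mathcal H^{-1}V_1\psi,V_1\psi\rangle=\frac{3n+2}{4(n+1)}\,\tau_1^2\,I_{2n+2}.$$
Substituting, we obtain
$$\mathcal Q=\frac{n^2I_{2n}}4\left[(\tau_2-\tau_3)^2-\frac{n}{2(2n+1)}|\tau|^2-\frac{3n^2}{2(n+1)(2n+1)}\tau_1^2\right].$$

The bracket must vanish for every ordering of the eigenvalues. Average over all orderings. Since $\sum\tau_i=0$, the averages of $\tau_1^2$ and $(\tau_2-\tau_3)^2$ are $|\tau|^2/n$ and $2|\tau|^2/(n-1)$. As $\tau(y_0)\ne0$, we get
$$\frac2{n-1}=\frac{n(n+4)}{2(n+1)(2n+1)},\qquad\text{that is,}\qquad n^3-5n^2-16n-4=0 .$$
An integer root $n\ge3$ would divide $4$, and $n=4$ gives $-84$. This contradiction proves Theorem A(2). ∎
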